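\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\conv}{\operatorname{conv}}

\title{Voronoi Diagrams of Points under Polyhedral Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Euclidean Voronoi diagram of $n$ points in $\R^d$ has $O(n^{\lceil d/2\rceil})$ cells. The same bound was conjectured for the $L_1$-norm, with points in general position. We disprove this, and we determine the worst-case complexity for every polyhedral norm in every dimension, up to a polylogarithmic factor. The exponent of $n$ is an integer that can be read off from the faces of the dual ball. It is $d-(2+o(1))\,d/\log_2 d$ for the $L_1$-norm and $\lfloor (2d+1)/3\rfloor$ for the tropical norm. The worst polyhedral norms on $\R^d$ have complexity $\Theta(n^{d-1})$.
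\end{abstract}

\section{Introduction}

A convex polytope $B\subset\R^d$ with the origin in its interior is the unit ball of a distance function. Let $P=B^*$ be the dual polytope and $Y$ its set of vertices. The length of a vector $v\in\R^d$ is
\[
\|v\| \,=\, \min\{\lambda\ge 0 : v\in\lambda B\} \,=\, \max_{y\in Y}\,\langle y,v\rangle .
\]
We call this a \emph{polyhedral norm}, although we never need the symmetry $B=-B$. Throughout, $d\ge2$, and all implied constants may depend on $B$.

Given a set $S\subset\R^d$ of $n$ \emph{sites} and a point $x\in\R^d$, we consider the problem
\begin{equation}\label{eq:problem}
\text{Minimize }\ \|p-x\|\ \text{ subject to }\ p\in S .
\end{equation}
Let $r$ be the optimal value and $p$ an optimal site. The \emph{type} of $p$ is the face of $B$ whose relative interior contains $(p-x)/r$. If $r=0$ then the type is $B$. We label $x$ by its optimal sites together with their types. The \emph{cells} of the \emph{Voronoi diagram} are the connected components, of any dimension, of the sets on which this label is constant.

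We say that $S$ is in \emph{general position} if, for each $y\in Y$, the $n$ numbers $\langle y,p\rangle$ are distinct. Some such hypothesis is customary, since bisectors can otherwise have interior points. Our object of study is
\[
V_B(n) \,=\, \text{the largest number of cells for $n$ sites in general position.}
\]

For the Euclidean norm, the worst-case complexity is $\Theta(n^{\lceil d/2\rceil})$; see \cite{BY}. Boissonnat, Sharir, Tagansky and Yvinec \cite{BSTY} obtained the same order when $B$ is a cube or a simplex, and for the $L_1$-norm on $\R^3$. Icking and Ma \cite{IM} proved the quadratic bound for all polytopes $B\subset\R^3$. The $L_1$-diagram was conjectured to have the Euclidean complexity in every dimension \cite[Chapter 18]{BY}. To our knowledge, the order of $V_B(n)$ has remained open for $d\ge4$, both for the $L_1$-norm and in general. The theory of envelopes gives the upper bound $O(n^d\alpha(n))$, where $\alpha$ is the inverse Ackermann function \cite{Ede}. For the tropical norm, Criado, Joswig and Santos \cite{CJS} compute the diagram in expected time $O(n^d\log n)$. Aronov \cite{Aro} found Voronoi diagrams of complexity $\Omega(n^{d-1})$, but his sites are not points.

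Our point of departure is the work of \c{C}elik, Jamneshan, Mont\'ufar, Sturmfels and Venturello \cite{CJMSV} on the Wasserstein distance to a variety. They sort optimal points by type. Once the type is fixed, the problem is confined to a linear space attached to that face, and its complexity is governed by the dimension of that space. This idea was developed for Voronoi cells and medial axes of varieties in \cite{BKV,DKLTW}. We apply it to several nearest sites at once. Each site lies close to some face of the ball, and this confines the ball to the vicinity of a linear space. We take these spaces in order of their distance from the ball. The faces alone then decide which sites contribute a factor of $n$ to the count.

The outcome is an integer $\gamma(P)$ such that $V_B(n)$ has order $n^{\gamma(P)}$, up to a power of $\log n$. This is stated in Section~\ref{sec2}, along with its consequences for specific norms and a counterexample to the $L_1$-conjecture in $\R^4$. In Section~\ref{sec3} we translate types into linear algebra and prove the lower bound. The upper bounds are the topic of Section~\ref{sec4}. In Section~\ref{sec5} we compute $\gamma(P)$ for the polytopes that interest us.

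\section{Explicit Exponents}\label{sec2}

An affine function \emph{cuts} a face of $P$ if it takes both positive and negative values on that face. A sequence $G_1,\ldots,G_m$ of proper faces of $P$ is a \emph{cutting sequence} if each $G_i$ is cut by an affine function that vanishes on $G_1\cup\cdots\cup G_{i-1}$. The \emph{cutting number} $\gamma(P)$ is the largest length of a cutting sequence. Here is our main result.

\begin{theorem}\label{thm:main}
For every polyhedral norm on $\R^d$, with unit ball $B$ and dual ball $P$, there is a constant $c$ such that
\[
V_B(n)=\Omega\bigl(n^{\gamma(P)}\bigr)\qquad\text{and}\qquad V_B(n)=O\bigl(n^{\gamma(P)}(\log n)^{c}\bigr).
\]
The lower bound holds on a nonempty open set of configurations $S$, and it holds already for the number of distinct sets of optimal sites in \eqref{eq:problem}.
\end{theorem}

Thus the exponent stays the same if one imposes a stronger genericity condition on $S$, or if one does not subdivide cells according to types. The next theorem gives its range. At the top of that range there is no logarithmic factor.

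\begin{theorem}\label{thm:range}
We always have $\lceil d/2\rceil\le\gamma(P)\le d-1$ and $V_B(n)=O(n^{d-1})$. For each $d$, there is a centrally symmetric polytope $B\subset\R^d$ with $V_B(n)=\Theta(n^{d-1})$.
\end{theorem}

The dual ball of the $L_1$-norm is the cube. After passing to cumulative sums, this norm is the Wasserstein distance between distributions on a path with $d+1$ states; cf.~\cite[\S 4]{CJMSV}.

\begin{theorem}\label{thm:cube}
The cutting number $\gamma_d$ of the $d$-cube satisfies $\gamma_d\ge\lfloor(2d+1)/3\rfloor$, and
\[
\gamma_d \,=\, d-(2+o(1))\,\frac{d}{\log_2 d}\qquad\text{as } d\to\infty .
\]
It equals $\lceil d/2\rceil$ precisely for $d=2,3,5$. Hence the $L_1$-conjecture fails for $d=4$ and for all $d\ge6$. In $\R^4$, the worst-case complexity of the $L_1$-diagram is $\Theta(n^3)$.
\end{theorem}

The \emph{tropical norm} on $\R^{d+1}/\R\mathbf{1}$ is $\max_{a,b}\,(v_a-v_b)$. Its unit ball is the Lipschitz polytope of the discrete metric. Its dual ball is the root polytope $\conv\{e_a-e_b : a\ne b\}$.

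\begin{theorem}\label{thm:tropical}
The $d$-dimensional root polytope has cutting number $\lfloor(2d+1)/3\rfloor$.
\end{theorem}

Table~\ref{tab} compares these exponents. The first departure from the Euclidean row occurs at $d=4$, and it can be checked by hand.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|c|c|c|c|}
\hline
Norm & $d=2$ & $d=3$ & $d=4$ & $d=5$ & $d=6$ & $d=7$\\ \hline
Euclidean, $L_\infty$ & 1&2&2&3&3&4\\
tropical & 1&2&3&3&4&5\\
$L_1$ & 1&2&3&3&$\ge4$&$\ge5$\\
worst polyhedral & 1&2&3&4&5&6\\ \hline
\end{tabular}
\caption{The exponent of $n$ in the worst-case complexity of the Voronoi diagram.}\label{tab}
\end{table}

\begin{example}\label{ex:four}
Fix the $L_1$-norm on $\R^4$ and a positive integer $N$, and set $M=8N^2$. For $1\le i,j,k\le N$, we take the $3N$ sites
\[
p_i=(i,M,M,M),\quad q_j=(M,j,-M,-M),\quad u_k=\bigl(2N-\tfrac32M,\,2N-\tfrac32M,\,4Nk,\,-4Nk\bigr).
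\]
Given a triple $(i,j,k)$, put $\lambda=4N-\frac32(i+j)$ and $r=3M-\frac12(i+j)$. Note that $N\le\lambda<4N$. Define $x$ by
\[
x_1=i,\qquad x_2=j,\qquad x_3+x_4=\tfrac12(i-j),\qquad x_3-x_4=8Nk+\lambda .
\]
All coordinates of $x$ lie in $(-M,M)$. Using $|a|+|b|=\max(|a+b|,|a-b|)$, we find
\begin{gather*}
\|p_{i'}-x\|=r+|i-i'|,\qquad \|q_{j'}-x\|=r+|j-j'|,\\
\|u_{k'}-x\|=r-\lambda+|8N(k-k')+\lambda| .
\end{gather*}
So the optimal sites are exactly $p_i,q_j,u_k$. Near $x$, the two differences between their distances form an invertible affine function of $(x_3,x_4)$. Therefore all $N^3$ triples survive any small perturbation of the sites.

Behind this example is the cutting sequence $(*,1,1,1)$, $(1,*,-1,-1)$, $(-1,-1,*,*)$ in the cube $[-1,1]^4$, where $*$ marks a free coordinate. These faces are cut by $y_1$, by $2y_2-y_3-1$, and by $y_3-y_4$.
\end{example}

\section{Types and Contacts}\label{sec3}

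We identify the ball $x+rB$ with the point $z=(x,r)\in\R^{d+1}$. Each $y\in\R^d$ gives a linear form $\hat y(z)=\langle y,x\rangle+r$. The \emph{slack} of a site $p$ in direction $y$ is
\[
s_y(z,p)\,=\,\hat y(z)-\langle y,p\rangle .
\]
This is an affine function of $y$. Its value at $y=0$ is $r$, and its minimum over $P$ is $r-\|p-x\|$. We call $z$ \emph{free} if this minimum is nonpositive for every site. A \emph{contact} of $z$ is a pair $(p,y)\in S\times Y$ such that the minimum is zero and is attained at $y$. We refer to $\hat y$ as the \emph{normal} of the contact.

The vertices $y$ in the contacts of a fixed site $p$ are the vertices of the face of $P$ dual to the type of $p$. The free points that have a contact form the graph of the optimal value function of \eqref{eq:problem}, and the label of $x$ is the set of contacts of the point above it. In general position, each $y$ occurs in at most one contact of $z$.

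A \emph{node} is a free point whose normals span the space of all linear forms on $\R^{d+1}$. A node is determined by $d+1$ of its contacts. Writing $f=|Y|$, there are at most $(fn)^{d+1}$ nodes.

\begin{lemma}\label{lem:cells}
The number of cells is at most $3^f$ times the number of nodes.
\end{lemma}

\begin{proof}
Lift the cells to the graph. Let $z$ be on the graph and let $z'$ be close to $z$. The signs of $\hat y(z'-z)$, for the normals $\hat y$ of $z$, determine whether $z'$ is on the graph and which contacts it has. So, near $z$, each cell is a union of cones in an arrangement of at most $f$ hyperplanes through $z$. Hence $z$ lies in the closure of at most $3^f$ cells.

On the closure of a cell we have $r=\|p-x\|$ for some site $p$. This closure therefore has a point $z$ at which $(r,x_1,\ldots,x_d)$ is lexicographically minimal. If all normals of $z$ vanished on a vector $w\ne0$, then the closure would contain $z\pm tw$ for small $t$. This is impossible, so $z$ is a node.
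\end{proof}

For the lower bound, we place $N$ sites along each of $m$ short segments. This extends the classical quadratic example with sites on two skew lines in $\R^3$. Our segments touch prescribed faces of $B$, and their lengths are of very different orders.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Let $G_1,\ldots,G_m$ be a cutting sequence, with cutting functions $w_i(y)=\langle y,\xi_i\rangle+\theta_i$. After scaling, $w_i$ takes a value $\ge1$ and a value $\le-1$ on $G_i$. Since $G_i$ is proper, there is $b_i\in\R^d$ with $\langle y,b_i\rangle=1$ on $G_i$ and $\langle y,b_i\rangle<1$ on $P\setminus G_i$. Set $N=\lfloor n/m\rfloor$ and $\epsilon_i=\epsilon^{m+1-i}$, where $\epsilon>0$. We define sites and balls by
\[
p_{i,a}=b_i+\epsilon_i\bigl(a\,(\xi_i+\theta_ib_i)-\tfrac14b_i\bigr),\qquad
z(t)=(0,1)+\sum_{j=1}^m\epsilon_jt_j\,(\xi_j,\theta_j),
\]
for $a=1,\ldots,N$ and $t\in[0,N+1]^m$. If $y\in G_i$ then $w_j(y)=0$ for $j>i$, and hence
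\[
s_y(z(t),p_{i,a})\,=\,\epsilon_i\bigl(\tfrac14+(t_i-a)\,w_i(y)\bigr)+\sum_{j<i}\epsilon_jt_jw_j(y).
\]
If $y\in Y\setminus G_i$ then the slack tends to $1-\langle y,b_i\rangle>0$ as $\epsilon\to0$. Let $g_{i,a}(t)$ be the minimum of these slacks over $Y$. Uniformly in $t$, we obtain
\[
\lim_{\epsilon\to0}\ g_{i,a}(t)/\epsilon_i\,=\,\tfrac14+\min_{y\in G_i}\,(t_i-a)\,w_i(y).
\]
We can therefore fix $\epsilon$ so small that
\begin{equation}\label{eq:signs}
g_{i,a}(t)>0\ \text{ if } t_i=a,\qquad g_{i,a}(t)<0\ \text{ if } |t_i-a|\ge\tfrac12 .
\end{equation}
Put the remaining $n-mN$ sites outside all the balls $z(t)$. By compactness, these conditions persist under small perturbations of the sites.

Now fix $(a_1,\ldots,a_m)\in\{1,\ldots,N\}^m$ and consider the box $\prod_i[a_i,a_i+\frac12]$. The Poincar\'e--Miranda theorem \cite{Kul} says that $m$ continuous functions on an $m$-dimensional box have a common zero if the $i$th function has opposite signs on the $i$th pair of opposite facets. By \eqref{eq:signs}, this applies to $g_{1,a_1},\ldots,g_{m,a_m}$. All other $g_{i,a}$ are negative on the box. At the common zero $t$, the optimal sites for the center of $z(t)$ are exactly $p_{1,a_1},\ldots,p_{m,a_m}$. This gives $N^m$ distinct sets of optimal sites.
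\end{proof}

For a face $G$ of $P$, let $L_G$ be the linear span of $\{\hat y:y\in G\}$. Affine functions of $y$ are the maps $y\mapsto\hat y(w)$ with $w\in\R^{d+1}$. Given a space $W$ of linear forms, we call $G$ \emph{cuttable over $W$} if it is cut by such a function with $w$ annihilated by $W$. A sequence of proper faces is thus a cutting sequence if and only if each $G_i$ is cuttable over $W_{i-1}$, where
\begin{equation}\label{eq:flag}
W_0=0\qquad\text{and}\qquad W_i=L_{G_1}+\cdots+L_{G_i}.
\end{equation}
For distinct $y,y'\in Y$, let $G(y,y')$ be the smallest face containing both. It may be $P$ itself. We record four estimates for later use.

\begin{lemma}\label{lem:constants}
There is a constant $C\ge2$, depending only on $B$, with the following properties.
\begin{enumerate}
\item[(a)] If $p$ lies in the ball $z=(x,r)$ then $0\le s_y(z,p)\le Cr$ for all $y\in Y$.
\item[(b)] If $(p,y)$ is a contact of $z$ then $s_v(z,p)\le C\,s_{y'}(z,p)$ for all $v\in G(y,y')$. In particular, $r\le C\,s_{y'}(z,p)$ if $G(y,y')=P$.
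\item[(c)] If the forms $\hat y$ with $y\in Y_0\subseteq Y$ are a basis, then $|\hat v(w)|\le C\max_{y\in Y_0}|\hat y(w)|$ for all $v\in P$ and $w\in\R^{d+1}$.
\item[(d)] Let $\emptyset\ne U\subseteq Y$. If $G(y,y')$ is not cuttable over the span of $\{\hat v:v\in U\}$, then there is $\alpha\in[0,1]$ such that $|\alpha\hat y(w)-(1-\alpha)\hat y'(w)|\le C\max_{v\in U}|\hat v(w)|$ for all $w\in\R^{d+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many choices of $y,y',Y_0,U$, so we may treat each separately. Parts (a) and (c) hold because $B$ and $P$ are bounded. For (b), the midpoint of $y$ and $y'$ is a convex combination of all vertices of $G(y,y')$ with positive weights. The slack is affine and nonnegative on $P$, and its value at the midpoint is $\frac12s_{y'}(z,p)$. This bounds the slack at each of those vertices. For (d), the segment from $\hat y$ to $-\hat y'$ must meet the given span. Otherwise a separating vector $w$ is annihilated by the span and has $\hat y(w)>0>\hat y'(w)$, so it cuts $G(y,y')$.
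\end{proof}

\section{Counting Nodes}\label{sec4}

Fix $S$ in general position. By Lemma~\ref{lem:cells}, it suffices to count nodes. We shall show that a node is almost determined by at most $\gamma(P)$ of its sites and the rough sizes of their slacks. Slacks can range over arbitrarily many scales, so we first round them. For this we borrow the canonical intervals of a range tree.

For $y\in Y$, let $T_y\subset\R$ consist of the numbers $\langle y,p\rangle$ for all sites $p$ and the numbers $\hat y(z)$ for all nodes $z$. Split $T_y$ into a lower and an upper half, of sizes differing by at most one, and repeat until only singletons remain. The sets that arise, including $T_y$, are the \emph{blocks}. Since $|T_y|$ is polynomial in $n$, each element lies in at most $h=O(\log n)$ blocks.

If $z$ is a node and $s_y(z,p)\ge0$, then the \emph{rounded slack} $\sigma_y(z,p)$ is the diameter of the smallest block containing $\langle y,p\rangle$ and $\hat y(z)$. It is at least $s_y(z,p)$. For fixed $p$ and $y$, it takes at most $h$ values.

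\begin{lemma}\label{lem:blocks}
Let $I$ be an interval with endpoints in $T_y$. Suppose that $I$ contains more than $2h$ intervals $[\langle y,p_a\rangle,\hat y(z_a)]$ with pairwise disjoint interiors. Then $\sigma_y(z_a,p_a)$ is at most the length of $I$ for some $a$.
\end{lemma}

\begin{proof}
If one of the intervals is a point, then its rounded slack is zero. Otherwise, each interval covers the gap between the two halves of its smallest block, so these blocks are distinct. A block that meets $I$ without lying in $I$ contains an endpoint of $I$. There are at most $2h$ such blocks.
\end{proof}

We now attach a cutting sequence to each node $z$ with $r>0$. The other nodes are the $n$ points $(p,0)$. List all triples $(p,y,y')$ such that $(p,y)$ is a contact of $z$ and $G(y,y')$ is a proper face. The \emph{weight} of the triple is $\sigma_{y'}(z,p)$. In step $t$, consider the triples whose face is cuttable over $W_{t-1}$, with notation as in \eqref{eq:flag}. Choose one of least weight, and call its site $p_t$, its face $G_t$ and its weight $\rho_t$. Stop when no triple qualifies.

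The result is a cutting sequence $G_1,\ldots,G_m$, so $m\le\gamma(P)$. We have $m\ge1$, because the edges of $P$ are proper faces and are cuttable over $0$. A face that is cuttable over $W_t$ is cuttable over $W_{t-1}$, so $\rho_1\le\cdots\le\rho_m$.

Set $\eta=1/(2C^2)$, and choose $Y_0\subseteq Y$ indexing a basis among the normals of $z$. The \emph{signature} of $z$ consists of $Y_0$, the triples $(p_t,G_t,\rho_t)$ for $t=1,\ldots,m$, and the integers
\[
\bigl\lfloor s_v(z,p_t)/(\eta\rho_t)\bigr\rfloor\qquad\text{for } v\in Y\cap G_t \text{ and } \rho_t>0 .
\]
By Lemma~\ref{lem:constants}(b), these integers lie between $0$ and $C/\eta$, and the slacks in question vanish when $\rho_t=0$. Hence there are $O((nh)^{\gamma(P)})$ signatures. Two nodes $z,z'$ with the same signature satisfy
\begin{equation}\label{eq:close}
|\hat v(z-z')|\,\le\,\eta\rho_t\qquad\text{for all } v\in Y\cap(G_1\cup\cdots\cup G_t)\text{ and all } t\le m .
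\end{equation}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Fix a positive integer $K$ such that
\[
\kappa:=C^2(1-C^{-2})^{K-1}\,<\,1/(C^2+1),
\]
and set $\ell=f(2h+K)+1$. We claim that fewer than $\ell^{3^f}$ nodes share a signature. This gives the theorem with $c=\gamma(P)+3^f$.

Suppose not. By the Erd\H{o}s--Szekeres theorem, any sequence of $k^3$ real numbers has a subsequence of length $k$ that is strictly monotone or constant. Sort the nodes by radius and apply this $f$ times. We get distinct nodes $z_1,\ldots,z_\ell$ with the same signature, such that the radii $r_a$ are weakly monotone and each sequence $\hat y(z_a)$, for $y\in Y$, is strictly monotone or constant.

Choose $y\in Y_0$ maximizing $\Delta=|\hat y(z_\ell-z_1)|$. Then $\Delta>0$. After reversing the order if necessary, $\hat y(z_a)$ is strictly increasing. Let $(q_a,y)$ be the contact of $z_a$ with normal $\hat y$. The sites $q_a$ are distinct. For $a<\ell$, the node $z_{a+1}$ is free and $s_y(z_{a+1},q_a)>0$. So there is a vertex $y'\ne y$ with $s_{y'}(z_{a+1},q_a)\le0$, which gives
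\begin{equation}\label{eq:sandwich}
\hat y'(z_{a+1})\,\le\,\langle y',q_a\rangle\,\le\,\hat y'(z_a).
\end{equation}
Fix a vertex $y'$ that satisfies \eqref{eq:sandwich} for a set $A$ of at least $2h+K$ indices $a$. By general position, the sequence $\hat y'(z_a)$ is not constant. Hence it is strictly decreasing. Put $\Delta'=\hat y'(z_1-z_\ell)$. Lemma~\ref{lem:constants}(c), with $v=y'$ and with $v=0$, yields
\begin{equation}\label{eq:dominant}
0<\Delta'\le C\Delta\qquad\text{and}\qquad |r_1-r_\ell|\le C\Delta .
\end{equation}
We distinguish two cases for the face $G=G(y,y')$.

\smallskip\noindent
\emph{Case 1: $G$ is proper.} By \eqref{eq:sandwich}, the intervals $[\langle y',q_a\rangle,\hat y'(z_a)]$ with $a\in A$ have disjoint interiors, and they lie in $[\hat y'(z_\ell),\hat y'(z_1)]$. Lemma~\ref{lem:blocks} gives $a\in A$ with $\sigma_{y'}(z_a,q_a)\le\Delta'$. The triple $(q_a,y,y')$ is on the list of $z_a$. Hence $G$ is cuttable over $W_0$ but not over $W_m$. Let $t$ be the first index such that $G$ is not cuttable over $W_t$. Our triple qualified in step $t$, so $\rho_t\le\Delta'$. We apply Lemma~\ref{lem:constants}(d) to $w=z_\ell-z_1$ and $U=Y\cap(G_1\cup\cdots\cup G_t)$. Together with \eqref{eq:close} and \eqref{eq:dominant}, this gives
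\[
\frac{\Delta'}{C}\,\le\,\alpha\Delta+(1-\alpha)\Delta'\,\le\,C\eta\rho_t\,\le\,\frac{\Delta'}{2C},
\]
a contradiction.

\smallskip\noindent
\emph{Case 2: $G=P$.} The site $p_1$ from the signature lies in every ball $z_a$. Its slacks $\tau_a=s_{y'}(z_a,p_1)$ decrease with $a$, and $0\le\tau_a\le Cr_a$. For $a\in A$, Lemma~\ref{lem:constants}(b) and \eqref{eq:sandwich} imply
\[
r_a\,\le\,C\,s_{y'}(z_a,q_a)\,\le\,C(\tau_a-\tau_{a+1}).
\]
Thus $r_a\le C\tau_a$ and $\tau_{a+1}\le(1-C^{-2})\tau_a$ for all $a\in A$. If $a$ and $b$ are the first and last elements of $A$, then
\[
r_b\,\le\,C\tau_b\,\le\,C(1-C^{-2})^{K-1}\tau_a\,\le\,\kappa r_a .
\]
The radii are positive and monotone, so they decrease and $r_\ell\le\kappa r_1$. On the other hand, $\Delta=s_y(z_\ell,p_1)-s_y(z_1,p_1)\le Cr_\ell$. Now \eqref{eq:dominant} gives $r_1\le(C^2+1)r_\ell\le(C^2+1)\kappa r_1<r_1$. This contradiction proves the claim.
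\end{proof}

The bound $O(n^{d-1})$ needs a different argument. We slide a ball from node to node until some site reaches a smaller face of the ball. Charging by sliding is a standard method in this subject \cite{BSTY,Tag}. We steer the motion by a line segment in the dual space, which keeps the number of moves bounded.

\begin{proof}[Proof of the bound $V_B(n)=O(n^{d-1})$ in Theorem~\ref{thm:range}]
For each vertex $b$ of $B$, add a new site near $-Rb$, keeping general position. For large $R$, all nodes remain nodes. Moreover, an old site $p$ cannot stay in contact along an infinite ray $z+tw$ of free points. Indeed, we would have $\hat y(w)\ge0$ on $P$, with equality only inside some facet $\langle y,b\rangle=1$. On that facet, the site near $-Rb$ has larger slacks than $p$. So all its slacks would become positive for large $t$.

We run the following argument in two settings. In the first, we fix a site $p$ and an edge $G$ of $P$, we put $W=L_G$, and we consider only nodes at which $p$ is in contact with both endpoints of $G$. In the second, $W=0$, $G=\emptyset$, no site is fixed, and we consider all nodes. Call such a node \emph{plain} if $p$ has no further contact and the normals of each other site in contact span a line modulo $W$.

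Modulo $W$, the forms $\hat y$ with $y\in Y\setminus G$ lie in an open half-space $H$. By general position, this applies to the normals of all sites other than $p$. So, at a plain node $z$, the normals of any such site are positive multiples of each other modulo $W$. Together they generate a pointed full-dimensional cone $Q(z)\subset H\cup\{0\}$. There are $O(1)$ possible cones.

Given a plain node $z$, draw a generic segment from the interior of $Q(z)$ to a point outside the closure of $H$. It leaves $Q(z)$ through the relative interior of a facet. Choose $w$ annihilated by $W$ and by that facet, and negative on the interior of $Q(z)$. We move along $z+tw$. Sites with normals in the facet keep their contacts, and so does $p$. The other sites in contact leave the ball for good. The ball stays free until a new contact appears. If none ever appears, we have found an infinite ray.

Otherwise let $z'$ be the first point with a new contact. A new contact of a site that stayed has $\hat y(w)<0$. An arriving site has a contact with $\hat y(w)>0$. In both events $z'$ is a node. If $z'$ is plain then only the second event occurs, and all new normals are positive on $w$. Hence $Q(z')$ meets $Q(z)$ in the chosen facet, and our segment enters $Q(z')$. We continue from $z'$ with the same segment. It visits each cone at most once, so after $O(1)$ moves we reach a node that is not plain, or an infinite ray. There are $O(1)$ possible directions $w$, and no move passes through a node. Each move can thus be retraced in $O(1)$ ways, and we conclude
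\begin{equation}\label{eq:charge}
\#\{\text{plain nodes}\}\,=\,O\bigl(\#\{\text{other nodes}\}+\#\{\text{lines carrying our infinite rays}\}\bigr).
\end{equation}

In the first setting, each such line is determined by $d-2$ further contacts. A node that is not plain is determined by a third contact of $p$ and $d-2$ further contacts, or by two contacts of one other site and $d-3$ further contacts. By \eqref{eq:charge}, there are $O(n^{d-2})$ nodes for each pair $(p,G)$. Summing over these pairs, there are $O(n^{d-1})$ nodes at which some site has more than one contact. These are the nodes that are not plain in the second setting. There, the infinite rays involve only new sites, so they lie on $O(1)$ lines. A second application of \eqref{eq:charge} completes the proof.
\end{proof}

\section{Cutting Numbers of Polytopes}\label{sec5}

It remains to study $\gamma(P)$. For a cutting sequence with flag \eqref{eq:flag}, we call $j_i=\dim W_i-\dim W_{i-1}$ the $i$th \emph{jump}. The jumps are positive, their sum is at most $d+1$, and $j_1\ge2$.

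\begin{lemma}\label{lem:jump}
If $j_i=1$ then the affine hull of $G_1\cup\cdots\cup G_{i-1}$ meets the relative interior of $G_i$. In that case, every face containing $G_1,\ldots,G_{i-1}$ also contains $G_i$.
\end{lemma}

\begin{proof}
The vertices of $G_i$ have images of both signs in the line $W_i/W_{i-1}$. So some convex combination $u$ of all of them, with positive weights, has $\hat u\in W_{i-1}$. A face containing $G_1,\ldots,G_{i-1}$ contains $u$, and hence it contains $G_i$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:range}]
Lemma~\ref{lem:jump} shows that $j_2\ge2$. This implies $\gamma(P)\le d-1$.

Suppose that $W_i$ has codimension at least two. Some facet $F$ has $\dim(W_i+L_F)\ge\dim W_i+2$. This is clear if $W_i=0$, and otherwise we take $F$ with $W_i\not\subseteq L_F$. A minimal face of $F$ with this property raises the dimension by exactly two. It has two vertices that are independent modulo $W_i$, so it is cuttable over $W_i$. Repeating this step gives $\gamma(P)\ge\lfloor(d+1)/2\rfloor=\lceil d/2\rceil$.

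Finally, choose pairwise non-parallel Euclidean unit vectors $u_1=e_1,u_2,\ldots,u_{d-1}$ in the plane spanned by $e_1$ and $e_2$. Let $E_i$ be the segment with endpoints $u_i\pm\epsilon e_{i+1}$, and let $P$ be the convex hull of the segments $\pm E_i$. For small $\epsilon$, the functional $\langle u_i,\cdot\rangle$ is maximized over $P$ exactly on $E_i$. The coordinate $y_{i+1}$ cuts this edge and vanishes on $E_1,\ldots,E_{i-1}$. Hence $\gamma(P)=d-1$, and Theorem~\ref{thm:main} gives $V_B(n)=\Omega(n^{d-1})$.
\end{proof}

\begin{example}
Let $P$ be a simplex or a cross polytope. The affine hull of any set of vertices is the affine hull of a face or, for the cross polytope, a coordinate subspace. It contains every proper face whose relative interior it meets. So all jumps are at least two, and $\gamma(P)=\lceil d/2\rceil$. This agrees with the exponents found in \cite{BSTY}.
\end{example}

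We next treat the cube. The quantity $2d/\log_2d$ is familiar from the coin-weighing problem \cite{CM,ER,Lin}. Our construction is modeled on Sylvester's doubling of Hadamard matrices, and a related recursion appears in \cite{CM}.

\begin{lemma}\label{lem:doubling}
Let $s\ge0$, $N=2^s$ and $d_s=s2^{s-1}+1$. The cube $[-1,1]^{d_s}$ has linearly independent vertices $v_1,\ldots,v_N$ and a sequence of $d_s-N$ edges, each cut by a linear function that vanishes on $v_1,\ldots,v_N$ and on the earlier edges.
\end{lemma}

\begin{proof}
The case $s=0$ is trivial. Suppose we have vertices $v_i$, edges $E_j$ and functions $w_j$ for some $s$. Choose linear forms $\lambda_i$ with $\lambda_i(v_i)=1$ and $\lambda_i(v_l)=0$ for $l\ne i$. Since $d_{s+1}=2d_s+N-1$, we can use coordinates $(y,y',g)$ on the next cube, where $g=(g_2,\ldots,g_N)$. We take the $2N$ independent vertices
\[
(v_i,v_i,\mathbf{1})\ \text{ for } i\ge1,\qquad (v_1,-v_1,\mathbf{1}),\qquad (v_i,-v_i,\mathbf{1}-2e_i)\ \text{ for } i\ge2 .
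\]
For $i=2,\ldots,N$, let $F_i$ be the edge through $(v_i,v_1,\mathbf{1})$ on which $g_i$ is free. The function
\[
g_i-\lambda_i(y')-\sum_{l\ne i}\lambda_l(y)
\]
vanishes on the $2N$ vertices and on all $F_l$ with $l\ne i$. It restricts to $g_i$ on $F_i$, so it cuts $F_i$. After the $F_i$ we list the edges $E_j\times\{v_1\}\times\{\mathbf{1}\}$, cut by $w_j(y)$, and then the edges $\{v_1\}\times E_j\times\{\mathbf{1}\}$, cut by $w_j(y')$. The total number is $N-1+2(d_s-N)=d_{s+1}-2N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
We begin with the bound $\gamma_d\ge\lfloor(2d+1)/3\rfloor$. For $d=3s+1$, name the coordinates of $[0,1]^d$ as $x_0$ and $x_l,a_l,b_l$ for $l=1,\ldots,s$. In the following faces, coordinates that are not mentioned are zero. First take the edge with $x_0$ free. Next, for each $l$, take the edge with $x_l$ free and $a_l=b_l=1$, cut by $2x_l-a_l$. Finally, for each $l$, take the square with $a_l,b_l$ free, cut by $a_l-b_l$. This is a cutting sequence of length $2s+1$. It also serves for $d=3s+2$. For $d=3s+3$, we use two more coordinates $x_{s+1},a_{s+1}$ to get one more edge.

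This bound exceeds $\lceil d/2\rceil$ for $d=4$ and $d\ge6$. For $d\le4$ it equals $d-1$, so Theorem~\ref{thm:range} settles those cases. For $d=5$, a cutting sequence of length four would have jumps $2,2,1,1$. The affine hull of $G_1\cup G_2$ would contain two coordinate directions. So it would be $\R^2\times\Lambda$, where $\Lambda$ is a line through two vertices of the $3$-cube. By Lemma~\ref{lem:jump}, $G_3$ projects to a face of the $3$-cube whose relative interior meets $\Lambda$, and which spans a plane together with $\Lambda$. This face is a square with diagonal $\Lambda$. Then $G_1,G_2,G_3$ span the hyperplane of a facet, and that hyperplane cuts nothing. Hence $\gamma_5=3$.

\smallskip
For the asymptotic lower bound, take the largest $s$ with $d_s\le d/(\log_2d)^2$. Then $s=(1+o(1))\log_2d$. Form $\lfloor d/d_s\rfloor$ groups of $d_s$ coordinates, and set the remaining coordinates to $1$. In each group in turn, run through the edges of Lemma~\ref{lem:doubling} while the other groups stay at $v_1$. This is a cutting sequence. Since $2^s/d_s\le2/s$, we get
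\[
\gamma_d\,\ge\,\lfloor d/d_s\rfloor\,(d_s-2^s)\,\ge\,d-d_s-2d/s\,=\,d-(2+o(1))\,d/\log_2d .
\]

For the upper bound, take a cutting sequence of length $m\ge1$ in $[0,1]^d$, and set $\delta=d+1-m$. At most $\delta$ steps have a jump larger than one. We identify $\hat y$ with $(y,1)\in\R^{d+1}$. The space $L_{G_i}$ is spanned by $\hat u$, for any one point $u\in G_i$, and the unit vectors $e_k$ of the free coordinates of $G_i$. One of these unit vectors is not in $W_{i-1}$. This is clear if $j_i\ge2$, and it follows from Lemma~\ref{lem:jump} if $j_i=1$. So every step adds one of $e_1,\ldots,e_d$ to the flag, and at most $d-m<\delta$ steps add more than one. Call a step \emph{thin} if its jump is one and it adds exactly one unit vector. There are at least $m-2\delta$ thin steps.

Consider a thin step that adds $e_k$. Lemma~\ref{lem:jump} gives a point $u$ in the relative interior of $G_i$ with $\hat u\in W_{i-1}$. The other free directions of $G_i$ lie in $W_{i-1}$. Subtracting them, we find
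\begin{equation}\label{eq:fraction}
\hat v+\theta e_k\in W_{i-1}\qquad\text{for a vertex $v$ and some } 0<\theta<1 .
\end{equation}

We now build a basis adapted to the flag. In step $i$ we use unit vectors from $L_{G_i}$, followed by one vector $\hat v$ for a vertex $v$ of $G_i$ if that is still needed. The latter happens only if $j_i\ge2$. We complete the basis of $W_m$ to a basis of $\R^{d+1}$ with unit vectors. Up to sign, its determinant is a minor of order at most $\delta$ with entries $0$ and $1$. By Hadamard's inequality, its absolute value is at most $\delta^{\delta/2}$.

The vectors chosen in step $i$ generate a sublattice of $(W_i\cap\Z^{d+1})/(W_{i-1}\cap\Z^{d+1})$. The product of the indices of these sublattices divides the determinant. In a thin step the index is at least two, because \eqref{eq:fraction} says that the class of $\hat v$ is not an integer multiple of the class of $e_k$. Therefore $m-2\delta\le\frac12\delta\log_2\delta$. Since $m=d+1-\delta$ and $\delta\le d$, we conclude that $\delta\ge(d+1)/(3+\frac12\log_2d)$.
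\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tropical}]
The proper faces of the root polytope are
\[
I\times J\,:=\,\conv\{e_a-e_b:a\in I,\ b\in J\},
\]
where $I,J$ are disjoint nonempty subsets of $\{1,\ldots,d+1\}$. On this face, the only linear relation among the coordinates indexed by $I\cup J$ is that their sum is zero.

In a cutting sequence, let $k_i$ be the number of indices that occur in $G_i$ but in no earlier face. Their coordinate functions vanish on the earlier faces. Hence $j_i\ge k_i-1$, and $j_i\ge k_i$ unless all indices of $G_i$ are new. These coordinates are nonzero on the relative interior of $G_i$, so $j_i=1$ implies $k_i=0$ by Lemma~\ref{lem:jump}. In all cases $k_i\le3(j_i-1)$. The roots on $k=\sum_ik_i$ indices span an affine space of dimension at most $k-1$, so $\sum_ij_i\le k$. This yields
\[
3m\,=\,3\sum_ij_i-3\sum_i(j_i-1)\,\le\,3k-k\,\le\,2(d+1).
\]
Suppose that equality holds. Then $\sum_ij_i=d+1$, and each face with $j_i\ge2$ has exactly three indices, all of them new. These faces have disjoint index sets, so they lie in a common facet. By Lemma~\ref{lem:jump} and induction, all faces of the sequence lie in that facet. This contradicts $\sum_ij_i=d+1$. Hence $3m\le2d+1$.

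For the converse, group the indices into $s=\lfloor(d+1)/3\rfloor$ triples $\{a_l,b_l,c_l\}$. Take the edges $\{a_l\}\times\{b_l,c_l\}$, cut by $y_{b_l}-y_{c_l}$. Then, for $l\ge2$, take the squares $\{a_1,a_l\}\times\{b_1,b_l\}$, cut by $y_{a_l}+y_{b_l}+y_{c_l}$. These are $2s-1$ faces, and the function $\varphi=\sum_ly_{a_l}-1$ vanishes on all of them. If one index $u$ is left over, we append $\{u\}\times\{a_1,b_1\}$, cut by $\varphi+\frac32y_u$. If two indices $u,u'$ are left over, we append $\{u,u'\}\times\{a_1\}$, cut by $y_u-y_{u'}$, and then $\{u\}\times\{b_1,u'\}$, cut by $\varphi+2y_u+2y_{u'}$. In each case the length is $\lfloor(2d+1)/3\rfloor$.
\end{proof}

We have reduced the growth exponent of polyhedral Voronoi diagrams to a finite computation with the faces of the dual ball. For a Wasserstein distance, this computation takes place in the Lipschitz polytope of the state space. Two finer questions are left open. We do not know whether the logarithmic factor in Theorem~\ref{thm:main} can always be removed, as it can when $\gamma(P)=d-1$. We also have no closed formula for the integers $\gamma_d$ beyond the asymptotics in Theorem~\ref{thm:cube}.

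\end{document}
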